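\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\val}{val}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
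\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ffrm}{\mathfrak m}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbX}{\mathbb X}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\wt}{\widetilde}

\title{Local-global compatibility for torsion Galois representations over CM fields, without a nilpotent ideal or residual hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{2}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be an imaginary CM field, let $F^+$ be its maximal totally real subfield, and put $d=[F^+:\bbQ]$. Let $n\geq 2$ and let $p$ be a prime. Our subject is the behaviour at $p$ of the Galois representations that Scholze \cite{Sch15} attached to the cohomology, torsion included, of the manifolds
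\[ X^U=\GL_n(F)\backslash \GL_n(\bbA_F)/U\times\bbR^\times U_\infty . \]
Here $U_\infty$ is a maximal compact subgroup of $\GL_n(F\otimes_\bbQ\bbR)$.

The following data are fixed throughout. We take a large finite extension $E/\bbQ_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. We take a finite set $S$ of rational primes, containing $p$ and the primes that ramify in $F$. The level $U=\prod_w U_w$ is an open subgroup of $\GL_n(\widehat\cO_F)$, with $U_w$ maximal for $w\nmid S$. It is assumed to be \emph{small} in the sense of \cite{NT16}: for some prime $q\neq p$ its elements are congruent to $1$ modulo $q$ (modulo $4$ if $q=2$).

For each place $v|p$ we take dominant weights $\lambda_v=(\lambda_\tau)_{\tau:F_v\hookrightarrow E}$, with associated algebraic representation $V_{\lambda_v}$, a finite-dimensional smooth $E$-representation $\sigma_v$ of $U_v$, and a $U_v$-stable lattice $\cV_v\subset\sigma_v\otimes V_{\lambda_v}$. Then $\cV=\otimes_{v|p}\cV_v$ defines a local system on $X^U$. Let $\bbT^S$ be the unramified Hecke algebra over $\cO$ of $\GL_{n,F}$ away from $S$, with its standard elements $T_w^j$, and put
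\[ P_w(X)=\sum_{j=0}^n(-1)^jq_w^{j(j-1)/2}T_w^jX^j . \]
Newton and Thorne introduced the Hecke algebra in the derived category,
\[ \bbT=\operatorname{im}\big(\bbT^S\to\End_{\mathbf D(\cO)}(R\Gamma(X^U,\cV))\big). \]
It acts on $H^*(X^U,\cV/\varpi^m)$ for every $m$. To each maximal ideal $\ffrm\subset\bbT$ there corresponds a semisimple representation $\overline\rho_\ffrm$ of $G_{F,S}$, and $\ffrm$ is called non-Eisenstein if $\overline\rho_\ffrm$ is absolutely irreducible. In the present notation their main theorem gives the following.

\begin{theorem}[{\cite[Theorem 1.3]{NT16}}]\label{thm_NT}
Suppose that the $p$-adic places of $F^+$ are unramified in $F$, that $\cV$ is the standard lattice in an algebraic representation, and that $\ffrm$ is non-Eisenstein. Then there are an ideal $I\subset\bbT_\ffrm$ with $I^4=0$ and a continuous representation $\rho_\ffrm:G_{F,S}\to\GL_n(\bbT_\ffrm/I)$ such that $\det(1-X\rho_\ffrm(\Frob_w))=P_w(X)$ for all $w\nmid S$.
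\end{theorem}

The conjectures needed for $R=\bbT$ theorems (\cite[Conjecture B]{CG18}, \cite[Conjecture 5.1.12]{GN22}) ask for more in two respects. One should have $I=0$, and at each $v|p$ the representation $\rho_\ffrm$ should satisfy the condition from $p$-adic Hodge theory that corresponds to $\cV_v$.

Caraiani, Gulotta, Hsu, Johansson, Mocz, Reinecke and Shih \cite{CGH20} showed that $I=0$ when $p$ splits completely in $F$, without information at $p$. Compatibility at $p$ was first proved in \cite{ACC23}, in the Fontaine--Laffaille and ordinary cases. Caraiani and Newton \cite{CN23} treated the crystalline case, and Hevesi \cite{Hev23} the potentially semistable case. These results hold modulo a nilpotent ideal, and they require $\ffrm$ to be non-Eisenstein and decomposed generic. They also require $F^+$ to be large. In \cite{CN23}, for example, the $p$-adic places of $F^+$ that remain after discarding the one below $v$ and one other must have total degree at least $d/2$. Recently A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW26} removed all such hypotheses for automorphic representations in characteristic $0$. For torsion classes their result holds up to an error killed by a bounded power of an auxiliary Hecke operator, which is not a unit at a non-generic $\ffrm$.

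Our aim is a statement with no error term and no hypothesis on $\ffrm$. We formulate the local condition as follows.

\begin{definition}\label{def_type}
A continuous representation $r:G_{F_v}\to\GL_n(\Qpbar)$ has \emph{type $(\lambda_v,\sigma_v)$} if it is de Rham, its $\tau$-Hodge--Tate weights are $\lambda_{\tau,i}+n-i$ $(1\leq i\leq n)$, and $\WD(r)^{F\text{-}\mathrm{ss}}\cong\rec^T(\pi)$ for an irreducible representation $\pi$ of $\GL_n(F_v)$ with $(\pi\otimes\sigma_v)^{U_v}\neq0$.
\end{definition}

Enlarge $E$ so that the maximal ideals of $\bbT$ have residue field $k$, and let $\ffrm$ be one of them. Let $R_v^\square$ be the universal lifting ring of $\overline\rho_\ffrm|_{G_{F_v}}$. Let $R_v^{\ps}$ be the universal deformation ring of the associated determinant, in the sense of Chenevier \cite{Che14}. We write $R_v^\square(\lambda_v,\sigma_v)$ and $R_v^{\ps}(\lambda_v,\sigma_v)$ for their quotients by the intersection of the kernels of the $\Qpbar$-points that come from representations of type $(\lambda_v,\sigma_v)$. If $U_v=\GL_n(\cO_{F_v})$ and $\sigma_v$ is trivial, then $R_v^\square(\lambda_v,\sigma_v)$ is Kisin's crystalline lifting ring \cite{Kis08}. Our first main theorem is the following.

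\begin{theorem}[Theorems \ref{thm_existence} and \ref{thm_lgc}]\label{thm_intro_main}
Suppose that $F$ contains an imaginary quadratic field $F_0$.
\begin{enumerate}
\item There is a continuous $n$-dimensional determinant $\cD$ of $G_{F,S}$ with values in $\bbT$ such that $\cD(1-X\Frob_w)=P_w(X)$ for all $w\nmid S$. If $\ffrm$ is non-Eisenstein, the localization of $\cD$ at $\ffrm$ comes from a representation $\rho_\ffrm:G_{F,S}\to\GL_n(\bbT_\ffrm)$.
\end{enumerate}
Suppose further that $p$ splits in $F_0$ and that $F^+$ has more than one $p$-adic place. Let $v$ be any $p$-adic place of $F$.
\begin{enumerate}\setcounter{enumi}{1}
\item For every maximal ideal $\ffrm\subset\bbT$, the map $R_v^{\ps}\to\bbT_\ffrm$ that classifies $\cD|_{G_{F_v}}$ factors through $R_v^{\ps}(\lambda_v,\sigma_v)$.
\item For every non-Eisenstein $\ffrm$, the map $R_v^\square\to\bbT_\ffrm$ that classifies $\rho_\ffrm|_{G_{F_v}}$ factors through $R_v^\square(\lambda_v,\sigma_v)$.
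\end{enumerate}
\end{theorem}

The main content is in parts 2 and 3. The prime $p$ may be $2$ and may ramify in $F^+$, and the weight and level at $p$ are arbitrary. For the residual representation we can also drop the hypothesis on $F^+$, so that imaginary quadratic fields are allowed. This is our second main theorem.

\begin{theorem}[Theorem \ref{thm_mod_p}]\label{thm_intro_mod_p}
Suppose that $F$ contains an imaginary quadratic field in which $p$ splits. Let $\ffrm\subset\bbT$ be a maximal ideal and let $v|p$. Then $\overline\rho_\ffrm|_{G_{F_v}}$ has the same semisimplification as the reduction of some representation of type $(\lambda_v,\sigma_v)$. If $\ffrm$ is non-Eisenstein, then $\overline\rho_\ffrm|_{G_{F_v}}$ has a lift of this type.
\end{theorem}

One expects all of Theorem \ref{thm_intro_main} to hold for every CM field and every $p$, and we do not achieve this. When $F^+$ has a single $p$-adic place we obtain only part 1 and Theorem \ref{thm_intro_mod_p}. We prove no compatibility at $p$ unless $p$ splits in $F_0$, and we do not discuss Hecke operators at $p$.

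We now outline the proof. In the work cited above, $X^U$ is placed in the boundary of a Shimura variety for $U(n,n)$. Compatibility at $p$ is then obtained from the vanishing theorem of Caraiani--Scholze \cite{CS24}, which allows classes of middle degree to be lifted to characteristic $0$. We make two changes.

The first is to use the Galois action on the cohomology of the Shimura variety. Let $\ell\neq p$ be a prime that splits completely in $F$. Refining Koshikawa's proof \cite{Kos21} of the vanishing theorem, we show that a class on the wrong side of the middle degree satisfies one of finitely many monomial relations between its Frobenius eigenvalue and its Satake parameters at $\ell$ (Theorem \ref{thm_vanishing}). Twisting $\overline\rho_\ffrm$ by a character does nothing to make it generic. However, after a suitable twist the boundary classes that interest us satisfy none of these relations. They then lie in a direct summand of the cohomology for which the vanishing theorem holds.

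The second is to replace $U(n,n)$ by a group of signature $(n+a,n)$, with $a$ large. The space $X^U$ still occurs in the boundary, attached to a parabolic subgroup $P=MN$, and we pair its cohomology with the constant functions on the definite group $U(a)$. As $a$ grows, the middle degree grows like $adn$ and $\dim N$ grows like $2adn$. Following \cite{CGH20}, we multiply by the top cohomology of $N$. The resulting classes lie so far above the middle degree that they extend to the whole Shimura variety, whether or not $\ffrm$ is Eisenstein.

We then pass to infinite level in every direction except those needed to remember $U_v$ and one ordinary projector at $v$. There our summand of the boundary cohomology lives in degrees that grow at most like $a[F_v:\bbQ_p]n$ on the deepest stratum, and it is below the middle degree on every stratum provided that $[F_v:\bbQ_p]<d$. The corresponding summand of the cohomology of the Shimura variety is therefore a single module, and all of it comes from characteristic $0$. No extensions of Hecke modules intervene, so no nilpotent ideal appears. Finally we extract $\rho_\ffrm|_{G_{F_v}}$ from the ordinary filtration of the lifts. This last step, and the use of parabolic ordinary parts for the purpose, are due to Caraiani and Newton \cite{CN23}. Theorem \ref{thm_intro_mod_p} follows from Theorem \ref{thm_intro_main} by the mod $p$ base change of Treumann--Venkatesh \cite{TV16}.

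The paper is arranged as follows. In \S\ref{sec_prelim} we collect some algebraic and local lemmas. In \S\ref{sec_shimura} we introduce the Shimura varieties and prove the vanishing theorem. In \S\ref{sec_boundary} we study their boundary and lift Hecke algebras to characteristic $0$. The main theorems are deduced in \S\ref{sec_galois}.

\subsection{Notation}

Frobenius elements are geometric, $\Art$ sends uniformizers to Frobenius elements, and the cyclotomic character has Hodge--Tate weight $-1$. For a representation $\pi$ of $\GL_j(F_w)$ we write $\rec^T(\pi)=\rec(\pi\otimes|\det|^{(1-j)/2})$. We fix an isomorphism $\Qpbar\cong\bbC$, normalize $\val$ by $\val(p)=1$, and put $d_v=[F_v:\bbQ_p]$ for $v|p$. From now on $F$ contains the imaginary quadratic field $F_0$. We put
\[ a=2dn^2,\qquad h=2n+a, \]
and we fix an odd prime $\ell\notin S$ that splits completely in $F$. The main theorems can be checked after a finite extension of $E$, and we make such extensions freely.

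\section{Preliminaries}\label{sec_prelim}

\subsection{Homological algebra}

The following lemma reduces statements about $\bbT$ to statements about individual cohomology groups.

\begin{lemma}\label{lem_derived}
The natural map $\bbT\to\prod_{i,m}\End_\cO(H^i(X^U,\cV/\varpi^m))$ is a closed embedding.
\end{lemma}
\begin{proof}
As $\bbT$ is compact, it suffices to prove injectivity. Write $H^i=H^i(X^U,\cV)$. Since $\cO$ is a discrete valuation ring, $R\Gamma(X^U,\cV)\cong\oplus_iH^i[-i]$. An element of the kernel acts as zero on $H^i=\varprojlim_mH^i(X^U,\cV/\varpi^m)$, so it is given by classes $f_i\in\Ext^1_\cO(H^i,H^{i-1})$. Its action on $H^{i-1}(X^U,\cV/\varpi^m)$ is induced by the connecting map $H^i[\varpi^m]\to H^{i-1}/\varpi^m$ of the extension $f_i$. These maps vanish for all $m$, so $f_i$ is a pure extension of finitely generated modules. It therefore splits.
\end{proof}

\subsection{Determinants}

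We use the following facts from \cite{Che14}, for determinants over a complete Noetherian local ring.
\begin{itemize}
\item[(D1)] By Amitsur's formula, a determinant of a group is a universal expression in the characteristic polynomials of group elements. If these have coefficients in a subring, or factor through a quotient group, then the same is true of the determinant (Lemma 1.12 and Corollary 1.14).
\item[(D2)] A determinant of a finite product of algebras is a product of determinants of the factors (Lemma 2.2).
\item[(D3)] If $\cD$ is a determinant of an algebra $R$ and $e\in R$ is idempotent, then $\cD_e(y)=\cD(y+1-e)$ is a determinant of $eRe$. Its dimension $j$ satisfies $\cD(1-Xe)=(1-X)^j$, and if $j=0$ then $e\in\ker\cD$ (Lemma 2.4).
\item[(D4)] A determinant whose reduction comes from an absolutely irreducible representation over the residue field comes from a representation, which is unique up to conjugacy (Theorem 2.22).
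\end{itemize}

Let $t>2nd+1$ be a prime different from $p$, and suppose that $\mu_t\subset\cO$. Let $\Psi_t$ be the set of Dirichlet characters $\psi$ of order $t$ whose conductor is a prime $l_\psi\notin S\cup\{\ell\}$ and which satisfy $\psi(\ell)\neq1$. Given any prime $l$, there are infinitely many $\psi\in\Psi_t$ with $l_\psi\neq l$ and $\psi(l)\neq1$. This follows from the Chebotarev density theorem for $\bbQ(\mu_t,\ell^{1/t},l^{1/t})$. We view $\psi$ as a character of $G_F$ and write $\psi(w)=\psi(\Frob_w)$.

The next lemma is a version of Scholze's separation argument \cite[\S5.3]{Sch15} that uses only twists in $\Psi_t$.

\begin{lemma}\label{lem_separation}
Let $A$ be a local $\cO$-algebra of finite cardinality. For each $w\nmid S$ let $f_w^+,f_w^0,f_w^-\in1+XA[X]$ have degrees at most $n,a,n$ respectively, and put
\[ f_w(Y,X)=f_w^+(YX)\,f_w^0(X)\,f_w^-(Y^{-1}X). \]
Suppose that for each $\psi\in\Psi_t$ there is a continuous $h$-dimensional determinant $\cD_\psi$ of $G_{F,S\cup\{l_\psi\}}$ over $A$ such that $\cD_\psi(1-X\Frob_w)=f_w(\psi(w),X)$ for all $w\nmid S\cup\{l_\psi\}$. Then there is a continuous $n$-dimensional determinant $\cD$ of $G_{F,S}$ over $A$ such that $\cD(1-X\Frob_w)=f_w^+(X)$ for all $w\nmid S$.
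\end{lemma}
\begin{proof}
The exponents of $Y$ in $f_w$ lie in $[-n,n]$, and differences of distinct elements of $\mu_t$ are units. So $f_w$ is determined by its values at $Y\in\mu_t-\{1\}$. Since $\psi,\dots,\psi^{t-1}$ all lie in $\Psi_t$, there is a locally constant function $f_\psi$ on $\{g\in G_{F,S\cup\{l_\psi\}}:\psi(g)\neq1\}$ whose value at each $\Frob_w$ in this set is $f_w$. By density, $f_\psi$ and $f_{\psi'}$ agree on the elements of $G_F$ at which both are defined.

Given $g\in G_F$, choose $\psi$ and an element $x$ of an inertia group above $l_\psi$ such that $\psi(gx)\neq1$. Put $f(g)=f_\psi(gx)$. If $(\psi',x')$ is a second choice with $l_{\psi'}\neq l_\psi$, then
\[ f_\psi(gx)=f_\psi(gxx')=f_{\psi'}(gxx')=f_{\psi'}(gx'). \]
Two choices with the same conductor can be compared with a third, so $f$ is well defined. It is locally constant and factors through every $G_{F,S\cup\{l_\psi\}}$, hence through $G_{F,S}$. For any $w\nmid S$ we can choose $\psi$ with $\psi(w)\neq1$, because $t>2d$. Thus $f(\Frob_w)=f_w$.

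Now fix $\psi$. By density, $\cD_\psi(1-Xg)=f(g)(\psi(g),X)$ for all $g$. By (D1), $\cD_\psi$ factors through $G_{F,S}\times\mu_t$. By (D2), applied to the idempotents of $A[\mu_t]$, we have $\cD_\psi=\prod_{j\in\bbZ/t}\cD_j\otimes\psi^j$ for determinants $\cD_j$ of $G_{F,S}$. Write $f(1)=f_w$ for some $w$. Then $f_w^+f_w^0f_w^-=(1-X)^h$, so $f(1)$ reduces to $(1-YX)^n(1-X)^a(1-Y^{-1}X)^n$ over the residue field. It follows that $\cD_1,\cD_0,\cD_{-1}$ have dimensions $n,a,n$, and that the other $\cD_j$ have dimension $0$. The identity
\[ f(g)(Y,X)=\cD_1(1-YXg)\,\cD_0(1-Xg)\,\cD_{-1}(1-Y^{-1}Xg) \]
holds for $Y\in\mu_t$, and therefore identically in $Y$. Comparing the coefficients of $Y^jX^j$, we see that $\cD=\cD_1$ has the required property.
\end{proof}

The idempotent argument in the next lemma comes from \cite[\S3]{CN23}. We need it without any assumption on residual multiplicities.

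\begin{lemma}\label{lem_idempotent}
Let $\wt A\to A$ be a homomorphism of finite local $\cO$-algebras with residue field $k$, where $\wt A$ is flat and reduced. Let $\wt\cD$ be a continuous determinant of $G_F$ over $\wt A$ whose image in $A$ is a product $\cD_1\cD_2$ of continuous determinants, with $\dim\cD_1=n$. Let $\overline\rho_1,\overline\rho_2$ be the semisimple residual representations of $\cD_1|_{G_{F_v}},\cD_2|_{G_{F_v}}$, and suppose that they have no common constituent. Suppose that for each $x:\wt A\to\Qpbar$ we have $x\circ\wt\cD=\det r_x$, where there is an exact sequence
\[ 0\to r_{x,2}\to r_x|_{G_{F_v}}\to r_{x,1}\to0 \]
in which $r_{x,1}$ has type $(\lambda_v,\sigma_v)$ and semisimplified reduction $\overline\rho_1$.

Then the map classifying $\cD_1|_{G_{F_v}}$ factors through $R_v^{\ps}(\lambda_v,\sigma_v)$. If $\cD_1=\det\rho$ for a residually absolutely irreducible $\rho:G_F\to\GL_n(A)$, then the map classifying $\rho|_{G_{F_v}}$ factors through $R_v^\square(\lambda_v,\sigma_v)$. Here the rings are those attached to the reductions of $\cD_1$ and $\rho$.
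\end{lemma}
\begin{proof}
Choose $y\in\cO[[G_{F_v}]]$ acting as $1$ on $\overline\rho_1$ and as $0$ on $\overline\rho_2$, and let $e=\lim_jy^{j!}$. This idempotent acts as $1$ on each $r_{x,1}$ and as $0$ on each $r_{x,2}$. Hence $er_x$ maps isomorphically onto $r_{x,1}$, and for $g\in G_{F_v}$ the action of $ege$ on the former corresponds to the action of $g$ on the latter.

Put $R=\wt A[[G_F]]$. The determinant $\wt\cD_e$ of $eRe$ specializes at $x$ to that of $er_x$. Since $\wt A$ embeds in $\prod_x\Qpbar$, the law $y\mapsto\wt\cD_e(eye)$ is a determinant of $G_{F_v}$ over $\wt A$, with specializations $\det r_{x,1}$. Its classifying map therefore factors through $R_v^{\ps}(\lambda_v,\sigma_v)$. By (D3) we have $e\in\ker\cD_2$ and $1-e\in\ker\cD_1$. So for $y\in R$ the image of $\wt\cD_e(eye)$ in $A$ is $\cD_1(y)$. This proves the first assertion.

In the situation of the second, $\rho(e)=1$. Thus $\rho$ restricts to a residually absolutely irreducible representation of $eRe$, whose determinant is the image of $\wt\cD_e$. By (D4), $\wt\cD_e=\det\wt\rho$ for some $\wt\rho:eRe\to M_n(\wt A)$ whose image over $A$ is conjugate to $\rho$. Moreover $x\circ\wt\rho\cong er_x$, since both have the same absolutely irreducible determinant. It follows that $g\mapsto\wt\rho(ege)$ is a representation of $G_{F_v}$ over $\wt A$ with specializations $r_{x,1}$, and that its image over $A$ is conjugate to $\rho|_{G_{F_v}}$. The condition of factoring through $R^\square_v(\lambda_v,\sigma_v)$ is invariant under conjugation, so we are done.
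\end{proof}

\subsection{Ordinary representations}\label{sec_ordinary}

Let $v|p$. Let $Q\subset\GL_h$ be the standard parabolic subgroup with blocks of sizes $n+a$ and $n$, let $N_Q$ be its unipotent radical, and put $z=\diag(p1_{n+a},1_n)\in\GL_h(F_v)$. Fix an integer $B$ such that $B+\lambda_{\tau,n}>n+a$ for all $\tau:F_v\hookrightarrow E$, and define dominant weights
\begin{equation}\label{eqn_mu} \mu_\tau=(\lambda_{\tau,1}-n-a,\dots,\lambda_{\tau,n}-n-a,\,-B,\dots,-B)\in\bbZ^h. \end{equation}
The $n$ largest of the numbers $\mu_{\tau,i}+h-i$ are the $\lambda_{\tau,i}+n-i$, and they exceed the others by at least $2$.

Let $c$ be so large that $1+p^cM_n(\cO_{F_v})$ lies in $U_v$ and acts trivially on $\sigma_v$. Let $K_v\subset\GL_h(\cO_{F_v})$ be the group of matrices congruent modulo $p^c$ to $\left(\begin{smallmatrix}1&*\\0&y\end{smallmatrix}\right)$ for some $y\in U_v$. It acts on $\sigma_v$ through $y$. For a smooth representation $\pi$ of $\GL_h(F_v)$, the operator $T_z=p^{B(n+a)d_v}[K_vzK_v]$ acts on $(\pi\otimes\sigma_v)^{K_v}$, where $z$ acts trivially on $\sigma_v$. The \emph{ordinary part} is the sum of the generalized eigenspaces with unit eigenvalue. The following lemma is of the kind proved in \cite[\S3]{CN23} and \cite{Hev23}.

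\begin{lemma}\label{lem_ordinary}
Let $\pi$ be an irreducible smooth $\Qpbar$-representation of $\GL_h(F_v)$. Let $r$ be a de Rham representation of $G_{F_v}$ with Hodge--Tate weights $\mu_{\tau,i}+h-i$ and $\WD(r)^{F\text{-}\mathrm{ss}}\cong\rec^T(\pi)$. Suppose that the ordinary part of $(\pi\otimes\sigma_v)^{K_v}$ is non-zero. Then $T_z$ acts on it by a scalar $u$, and there is an exact sequence $0\to r_2\to r\to r_1\to0$ in which $r_1$ has type $(\lambda_v,\sigma_v)$ and $\det r_2(\Art_{F_v}(p))=u$.
\end{lemma}
\begin{proof}
By Jacquet's lemma, the part of $(\pi\otimes\sigma_v)^{K_v}$ on which $T_z$ is invertible is identified with the invariants of the Levi part of $K_v$ in $\pi_{N_Q}\delta_Q^{-1}\otimes\sigma_v$. Under this identification $[K_vzK_v]$ corresponds to $z$. Let $\pi_2\otimes\pi_1$ be an irreducible constituent of $\pi_{N_Q}\delta_Q^{-1}$ that contributes a unit eigenvalue $u$. Then $(\pi_1\otimes\sigma_v)^{U_v}\neq0$ and $u=p^{B(n+a)d_v}\omega_{\pi_2}(p)$. The Weil representation underlying $\rec^T(\pi)$ is the one underlying $W_2\oplus W_1$, where
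\[ W_2=\rec^T(\pi_2),\qquad W_1=\rec^T(\pi_1\otimes|\det|^{-n-a}). \]

Define the slope of an irreducible Weil representation $W$ to be $\val\det W(\Art_{F_v}(p))/\dim W$, counted with multiplicity $\dim W$. Let $s_1\leq\dots\leq s_h$ be the slopes of $\WD(r)$. Let $k_j$ be the sum over $\tau$ of the $j^{\text{th}}$ smallest $\tau$-Hodge--Tate weight. Weak admissibility gives $s_1+\dots+s_j\geq k_1+\dots+k_j$ for all $j$. The formula for $u$ gives
\begin{equation}\label{eqn_det} \det W_2(\Art_{F_v}(p))=u\,p^{k_1+\dots+k_{n+a}}. \end{equation}
So equality holds for $j=n+a$, and the slopes of $W_2$ are $s_1,\dots,s_{n+a}$. The inequalities for $j=n+a\pm1$ now give $s_{n+a}\leq k_{n+a}$ and $s_{n+a+1}\geq k_{n+a+1}\geq k_{n+a}+2d_v$.

Twisting by $|\cdot|$, or applying the monodromy operator, changes slopes by $d_v$. The cuspidal supports corresponding to $W_2$ and $W_1$ are therefore disjoint and not linked. By \cite{Zel80}, $\pi$ is irreducibly induced from a representation of the Levi subgroup of $Q$ with these cuspidal supports. By the geometric lemma, its Jacquet module has exactly one constituent with these cuspidal supports, and it occurs with multiplicity one. Hence $T_z$ is scalar on the ordinary part, and $\rec^T(\pi)=W_2\oplus W_1$ as Weil--Deligne representations.

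The part of $\WD(r)$ of slopes $s_1,\dots,s_{n+a}$ defines a subobject of $D_{\mathrm{pst}}(r)$. Its Newton number equals the smallest possible Hodge number in its rank. It is therefore weakly admissible, and it carries the $n+a$ smallest Hodge--Tate weights for each $\tau$. Let $r_2\subset r$ be the corresponding subrepresentation. The quotient $r_1$ has type $(\lambda_v,\sigma_v)$, and the formula for $\det r_2$ follows from (\ref{eqn_det}).
\end{proof}

\section{Unitary Shimura varieties}\label{sec_shimura}

\subsection{Groups and local systems}

For $0\leq j\leq n$ let $G_j$ be the unitary similitude group over $\bbQ$ of the Hermitian form on $F^{2j+a}$ with matrix
\[ \begin{pmatrix}0&0&w_j\\0&1_a&0\\w_j&0&0\end{pmatrix}, \]
where $w_j$ is the antidiagonal permutation matrix of size $j$. We write $\operatorname{sim}:G_j\to\mathbb G_m$ for the similitude character, and we use the lattice $\cO_F^{2j+a}$ to define integral points. The group $G_j(\bbZ_l)$ is hyperspecial for $l\notin S$. If a prime $l$ splits in $F_0$ and $\mathfrak l$ is a place of $F_0$ above it, then $g\mapsto(\operatorname{sim}g,(g_w)_w)$ is an isomorphism
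\begin{equation}\label{eqn_split} G_j(\bbQ_l)\cong\bbQ_l^\times\times\prod_{w|\mathfrak l}\GL_{2j+a}(F_w). \end{equation}

The CM type induced from $F_0$ gives a PEL datum of type A and signature $(j+a,j)$. For a neat level $K$, we write $\Sh_j^K$ for the associated Shimura variety, with the model over $F_0$ given by the moduli problem. Its dimension is
\[ D_j=dj(j+a). \]
If $j\geq1$, the boundary of its minimal compactification has codimension at least $2$. All levels will have the form $K=K_SG_j(\widehat\bbZ^S)$, possibly after adding to $S$ some primes other than $\ell$. A \emph{finite coefficient module} is a smooth $\cO[K_S]$-module of finite cardinality. It defines an \'etale local system on $\Sh_j^K$. Cohomology is always taken over $\overline F_0$ and identified with Betti cohomology. It has commuting actions of $G_{F_0}$ and the Hecke operators. We put $G=G_n$, $\Sh^K=\Sh^K_n$ and $D=D_n$.

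For $1\leq r\leq n$ let $P_r=M_rN_r\subset G$ be the stabilizer of the span of the first $r$ basis vectors. We identify $G_{n-r}\times\Res_{F/\bbQ}\GL_r$ with $M_r$ by
\[ (g,y)\mapsto\diag\big(\operatorname{sim}(g)\,w_r{}^t\overline y^{-1}w_r,\ g,\ y\big). \]
Then
\begin{equation}\label{eqn_dims} \dim N_r=dr(2h-3r),\qquad D-D_{n-r}=dr(h-r). \end{equation}
We write $P=MN$ for $P_n=M_nN_n$.

Let $\wt\bbT^S$ be the unramified Hecke algebra of $G$ away from $S$. For $w\nmid S$ let $\wt P_w(X)\in\wt\bbT^S[X]$ be the polynomial whose value on an unramified representation is $\det(1-X\rec^T(\Pi_w)(\Frob_w))$, where $\Pi_w$ is its base change to $\GL_h(F_w)$. Let $\cS:\wt\bbT^S\to\bbT^S$ be the unnormalized Satake transform to $M$, followed by the character through which the Hecke algebra of $G_0$ acts on constant functions. The computation of \cite[\S5.1]{NT16}, with the middle block inserted, gives
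\begin{equation}\label{eqn_satake} \cS(\wt P_w)(X)=P_w(X)\cdot\prod_{i=n}^{n+a-1}(1-q_w^iX)\cdot P'_w(X). \end{equation}
Here the inverse roots of $P_w'$ are the $q_w^{h-1}\alpha^{-1}$, where $\alpha$ runs over the inverse roots of $P_{\overline w}$ and $\overline w$ is the conjugate of $w$.

We use the following known result. It combines Shin's base change theorem \cite{Shi14}, which allows any signature, with the existence and local-global compatibility of Galois representations for conjugate self-dual cusp forms \cite{Car14}. The deduction is as in \cite[Corollary 1.3]{HLTT16} and \cite[Theorem 2.3.3]{ACC23}.

\begin{theorem}\label{thm_shin}
Let $\pi$ be a discrete automorphic representation of $G(\bbA)$, unramified outside $S$, that is cohomological with coefficients in an irreducible algebraic representation $V$. There is a continuous semisimple representation $r_\pi:G_{F,S}\to\GL_h(\Qpbar)$ such that $\det(1-Xr_\pi(\Frob_w))$ is the value of $\wt P_w(X)$ on $\pi$ for all $w\nmid S$.

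Suppose that $p$ splits in $F_0$, let $v|p$, and let $\pi_v$ be the $\GL_h(F_v)$-component of $\pi_p$. Then $r_\pi|_{G_{F_v}}$ is de Rham and $\WD(r_\pi|_{G_{F_v}})^{F\text{-}\mathrm{ss}}\cong\rec^T(\pi_v)$. Its $\tau$-Hodge--Tate weights are $\mu_{\tau,i}+h-i$, where $\mu_\tau$ is the highest weight of $V$ at $\tau$.
\end{theorem}

\subsection{A vanishing theorem}\label{sec_vanishing}

Fix a place $\mathfrak l|\ell$ of $F_0$ and a Frobenius element $\Phi$ in its Weil group. Let $\cH_j$ be the unramified Hecke algebra of $G_j(\bbQ_\ell)$. Using (\ref{eqn_split}), we write cocharacters of the diagonal torus as $\nu=(\nu_0;(\nu_{w,i}))$, with $w|\mathfrak l$ and $1\leq i\leq2j+a$. A system of eigenvalues of $\cH_j[\Phi]$ in $\overline k$ is a pair $(\chi,\phi)$. Here $\phi\in\overline k^\times$ is the eigenvalue of $\Phi$, and $\chi$ is the Satake parameter. We view $\chi$ as a homomorphism from the cocharacter lattice to $\overline k^\times$, taken up to the Weyl group.

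Let $\cN_j$ be the finite set of rational cocharacters $\nu$ that satisfy the following conditions:
\begin{itemize}
\item $\nu_0=1$, and each $\nu_{w,i}$ lies in $[0,1]\cap\frac1{h!}\bbZ$;
\item $\sum_i\nu_{w,i}\in\{j,j+a\}$ for each $w$;
\item some $\nu_{w,i}$ is not an integer.
\end{itemize}
This set is stable under the Weyl group. It contains the vector of slopes of every non-ordinary point of the special fibre of $\Sh_j^K$ at $\mathfrak l$. Let $s$ be a positive multiple of $2(p-1)h!$. We call $(\chi,\phi)$ \emph{$s$-exceptional} if
\[ \phi^s=\chi(s\nu)^{\pm1} \]
for some $\nu\in\cN_j$ and some choice of sign. This condition is unchanged if $\chi$ or $\phi$ is inverted, or is multiplied by powers of $\ell^{1/2}$. So the normalizations in the references below make no difference.

\begin{theorem}\label{thm_vanishing}
There is an $s$, depending only on $F$, $n$, $p$ and $\ell$, with the following property. Let $0\leq j\leq n$, let $K$ be a neat level that is hyperspecial at $\ell$, and let $W$ be a finite coefficient module. Then every system of eigenvalues of $\cH_j[\Phi]$ that occurs in
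\[ H^i_c(\Sh_j^K,W)\ \text{ with }i>D_j,\qquad\text{or in}\qquad H^i(\Sh_j^K,W)\ \text{ with }i<D_j, \]
is $s$-exceptional.
\end{theorem}

We first recall the results on which the proof rests. We may assume that $j\geq1$. For each of the finitely many Newton strata $b$ at $\mathfrak l$, let $\bbX_b$ be the corresponding $\ell$-divisible group with PEL structure, $\nu_b$ its vector of slopes, and $J_b$ its group of self-quasi-isogenies. Let $C_b$ be the complex of compactly supported cohomology, with coefficients in $\overline k$, of the geometric generic fibre of the Rapoport--Zink space of $\bbX_b$. It has commuting actions of $\cH_j$, $J_b$ and the Weil group.
\begin{itemize}
\item[(a)] (Mantovan's product formula for compact supports, proved by Hamann--Lee \cite{HL23}.) For $K^\ell$ sufficiently small, $R\Gamma_c(\Sh_j^K,\overline k)$ has a finite filtration, compatible with $\cH_j$ and the Weil group, whose graded pieces are indexed by $b$. Up to a shift and a twist by characters with values in the powers of $\ell$, the piece indexed by $b$ is $C_b\otimes^\bbL_{J_b}V_b$. Here $V_b$ is the partially compactly supported cohomology of the Igusa variety, and $\cH_j$ and the Weil group act through $C_b$. For ordinary $b$ the piece is concentrated in degrees $\leq D_j$. (At infinite level at $\ell$ it is parabolically induced from $V_b$, to which Artin vanishing applies. One returns to level $K$ by taking derived coinvariants.)
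\item[(b)] Each $H^i(C_b)$ is a finitely generated smooth representation of $J_b$, and only finitely many are non-zero \cite[Theorem IX.3.1]{FS21}.
\item[(c)] (Koshikawa \cite[Theorem 1.3]{Kos21}.) Let $\varrho$ be an irreducible subquotient of the localization $H^i(C_b)_\chi$. Then the Fargues--Scholze parameter of $\varrho$, viewed as a parameter for $G_j$, is the unramified parameter attached to $\chi$, up to the normalizations mentioned above.
\end{itemize}
Fargues--Scholze parameters are compatible with central characters \cite[Theorem I.9.6]{FS21}. So in (c) the central element $\gamma_b=(s\nu_b)(\ell)\in J_b$ acts on $\varrho$ by $\chi(s\nu)^{\pm1}$, for some Weyl conjugate $\nu$ of $\nu_b$.

\begin{proof}[Proof of Theorem \ref{thm_vanishing}]
We first choose $s$. Within its isogeny class, we may take $\bbX_b$ to be defined over a finite field $\bbF_{\ell^{s_0}}$, with Frobenius endomorphism $(s_0\nu_b)(\ell)$. All of $J_b$ is then defined over that field. The Rapoport--Zink space acquires a model over $W(\bbF_{\ell^{s_0}})$. This gives an action of $\Gal(\overline\bbQ_\ell/\bbQ_{\ell^{s_0}})$ on $H^*(C_b)$, which has open stabilizers and commutes with $J_b$. By (b), this action factors through a finite quotient.

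The Weil descent datum is defined by composing the framing with the Frobenius isogeny of $\bbX_b$ \cite[3.48]{RZ96}. So the action of $\Phi^{s_0}$ through the Weil group differs from its action through this finite quotient by $(s_0\nu_b)(\ell)^{\pm1}$. We can therefore choose $s$, independently of $K$, such that
\begin{equation}\label{eqn_frob_central} \Phi^s=\gamma_b^{\pm1}\quad\text{on }H^*(C_b) \end{equation}
for all $j$ and $b$.

Suppose that $(\chi,\phi)$ is not $s$-exceptional. Choose a finite set of generators of the corresponding maximal ideal $\mathfrak q$ of $\cH_j[\Phi]\otimes\overline k$. Let $\operatorname{Kos}$ denote the tensor product with the Koszul complex on these generators, placed in non-positive degrees.

Let $b$ be non-ordinary. A cohomology group of $\operatorname{Kos}(H^i(C_b))$ is killed by $\mathfrak q$, so it is a subquotient of a finite sum of copies of $H^i(C_b)_\chi$. If it were non-zero, it would have an irreducible subquotient. On this subquotient $\gamma_b$ would act by $\phi^{\pm s}$, by (\ref{eqn_frob_central}), and also by $\chi(s\nu)^{\pm1}$ for some $\nu\in\cN_j$, by (c). This is a contradiction. Hence $\operatorname{Kos}(C_b)=0$.

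By (a), $\operatorname{Kos}(R\Gamma_c(\Sh_j^K,\overline k))$ is now concentrated in degrees $\leq D_j$. The cohomology of $\Sh_j^K$ is finite-dimensional. Nakayama's lemma, applied in the top non-vanishing degree, gives $H^i_c(\Sh_j^K,\overline k)_{\mathfrak q}=0$ for $i>D_j$.

Poincar\'e duality gives the assertion for $H^i(\Sh_j^K,\overline k)$ with $i<D_j$, still for small $K^\ell$. D\'evissage and the Hochschild--Serre spectral sequence extend it to all $K$ and $W$. A second application of duality gives the assertion for $H^i_c(\Sh_j^K,W)$.
\end{proof}

We fix this $s$ from now on, and we say \emph{exceptional} for $s$-exceptional. Let $Y$ be an $\cH_n[\Phi]$-module that is a union of submodules finitely generated over $\cO$. Then $Y$ is the direct sum of its localizations at maximal ideals. We write $Y^\circ$ for the sum of the localizations at the non-exceptional ones, and we put $Y[1/p]^\circ=Y^\circ[1/p]$. The functor $Y\mapsto Y^\circ$ is exact and commutes with direct limits.

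\section{The boundary cohomology of the $GU(n+a,n)$ Shimura variety}\label{sec_boundary}

\subsection{The strata}

Let $\iota:\Sh^K\to\Sh^{K,*}$ be the minimal compactification. It is the union of strata $Z_0=\Sh^K,Z_1,\dots,Z_n$, where $Z_r$ corresponds to $P_r$ and $Z_n$ is finite and closed. Let $W$ be a finite coefficient module. The Hecke operators and $G_{F_0}$ act on the long exact sequences obtained from $R\iota_*W$ and this stratification. They also act on the spectral sequences
\begin{equation}\label{eqn_ss} H^b_c(Z_r,R^q\iota_*W)\Rightarrow H_c^{b+q}(Z_r,R\iota_*W). \end{equation}

We recall Pink's description of the terms \cite[Theorem 4.2.1 and \S4.8]{Pin92}. Let $r\geq1$. The restriction of $R^q\iota_*W$ to $Z_r$ is a local system. Its stalk at a point represented by $g\in G(\bbA^\infty)$ is
\begin{equation}\label{eqn_stalk} H^q(\Gamma_g,W),\qquad\Gamma_g=\big(\GL_r(F)\ltimes N_r(\bbQ)\big)\cap gKg^{-1}. \end{equation}
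For $g\in G(\bbQ_S)$, let $X_{P_r,g}$ be the locally symmetric space of $P_r$ of level $P_r(\bbA^\infty)\cap gKg^{-1}$, and let $K_g$ be the image of this level in $G_{n-r}(\bbA^\infty)$. Then $X_{P_r,g}$ fibres over $\Sh_{n-r}^{K_g}$. The degree $q$ cohomology of the fibre with coefficients in $W$ is a finite coefficient module $W_g^q$ for $K_g$. It has a commuting action of the Hecke operators of $\GL_r$ away from $S$. Pink's theorem, pushed forward along the finite \'etale map $Z_r\to\coprod_g\Sh_{n-r}^{K_g}$, gives an isomorphism
\begin{equation}\label{eqn_pink} H_c^b(Z_r,R^q\iota_*W)\cong\bigoplus_{g\in P_r(\bbQ_S)\backslash G(\bbQ_S)/K_S}H^b_c(\Sh_{n-r}^{K_g},W_g^q). \end{equation}
It is $G_{F_0}$-equivariant, and $\wt\bbT^S$ acts on the right through the unnormalized Satake transform to $M_r$.

We write $X_P^K=X_{P_n,1}$. By (\ref{eqn_pink}), $H^*(X_P^K,W)$ is a direct summand of $H^*(Z_n,R\iota_*W)$. The resulting map $H^*(\Sh^K,W)\to H^*(X_P^K,W)$ is restriction to the corresponding face of the Borel--Serre compactification.

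\begin{lemma}\label{lem_strata}
If $0\leq r\leq n$ and $b>D_{n-r}$, then $H^b_c(Z_r,R^q\iota_*W)^\circ=0$ for all $q$.
\end{lemma}
\begin{proof}
For $r=0$ this is Theorem \ref{thm_vanishing}. Let $r\geq1$, and let $(\chi,\phi)$ occur in this cohomology group. By (\ref{eqn_pink}), after applying an element of the Weyl group and multiplying by powers of $\ell^{1/2}$, the restriction $\chi'$ of $\chi$ to $G_{n-r}$ is such that $(\chi',\phi)$ occurs in some $H_c^b(\Sh_{n-r}^{K_g},W^q_g)$. Theorem \ref{thm_vanishing} gives $\nu'\in\cN_{n-r}$ with $\phi^s=\chi'(s\nu')^{\pm1}$. The image of $\nu'$ in $G$ is obtained by adjoining $r$ entries $1$ and $r$ entries $0$ at each $w|\mathfrak l$, so it lies in $\cN_n$. Thus $(\chi,\phi)$ is exceptional.
\end{proof}

\subsection{Two estimates}

\begin{proposition}\label{prop_extend}
If $i\geq\dim N$, then $H^i(\Sh^K,W)^\circ\to H^i(X_P^K,W)^\circ$ is surjective.
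\end{proposition}
\begin{proof}
It suffices to show that $H_c^{i+1}(Z_r,R\iota_*W)^\circ=0$ for $0\leq r<n$. A neat arithmetic subgroup of $\GL_r(F)$ has cohomological dimension less than $dr^2$ when $r\geq1$. So by (\ref{eqn_ss}), (\ref{eqn_stalk}) and Lemma \ref{lem_strata}, $H^*_c(Z_r,R\iota_*W)^\circ$ vanishes above degree $D_{n-r}+dr^2+\dim N_r$, where $N_0=1$. Put $j=n-r\geq1$. By (\ref{eqn_dims}),
\[ \dim N-(D_{n-r}+dr^2+\dim N_r)=d(aj-r^2-2rj). \]
This is non-negative, because $a\geq n^2\geq r^2+2r$.
\end{proof}

For a closed subgroup $H\subset G(\bbZ_S)$ and an integer $c\geq1$, let $K_c(H)\subset G(\widehat\bbZ)$ be the product of $H$ and the principal congruence subgroup of level $\prod_{l\in S}l^c$.

\begin{proposition}\label{prop_infinite}
Suppose that one of the following holds.
\begin{itemize}
\item[(A)] $H=1$.
\item[(B)] $p$ splits in $F_0$, $v|p$ is a place with $d_v<d$, and $H$ is a closed subgroup of the factor $\GL_h(\cO_{F_v})$ of $G(\bbZ_p)$ that fixes pointwise a subspace of $F_v^h$ of codimension $n$.
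\end{itemize}
Let $W$ be a finite coefficient module for some $K_c(H)$. Then for $i\geq D$ the map
\[ \varinjlim_cH^i_c(\Sh^{K_c(H)},W)^\circ\to\varinjlim_cH^i(\Sh^{K_c(H)},W)^\circ \]
is surjective.
\end{proposition}
\begin{proof}
It suffices to show that $\varinjlim_cH^i_c(Z_r,R\iota_*W)^\circ=0$ for $1\leq r\leq n$ and $i\geq D$. Let $e_r$ be the largest dimension of the $p$-adic Lie groups $N_r(\bbQ_p)\cap gHg^{-1}$, for $g\in G(\bbQ_p)$. We claim that
\begin{equation}\label{eqn_key} D_{n-r}+dr^2+e_r\leq D. \end{equation}
In case (A) we have $e_r=0$, and the claim follows from (\ref{eqn_dims}).

In case (B), let $Y_r\subset Y_{h-r}\subset F_v^h$ be the flag defining $P_r$. An element of the Lie algebra of the intersection maps $F_v^h$ into $Y_{h-r}$ and $Y_{h-r}$ into $Y_r$. It also kills a subspace of codimension $n$ that depends only on $g$. The restrictions of such elements to $Y_{h-r}$ therefore span an $F_v$-space of dimension at most $nr$. Those with zero restriction span a space of dimension at most $r(h-r)$. So $e_r\leq d_vr(h-r+n)$. By (\ref{eqn_dims}), the claim now follows from
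\[ dr+d_vn\leq2dn\leq a\leq(d-d_v)(h-r). \]

By (\ref{eqn_ss}), Lemma \ref{lem_strata} and (\ref{eqn_key}), it remains to prove the following. If $q\geq dr^2+e_r$ and $c$ is given, then the transition map on $R^q\iota_*W|_{Z_r}$ from level $K_c(H)$ to level $K_{c'}(H)$ is zero for large $c'$.

For $g\in G(\bbQ_p)$ put $N_{g,c}=N_r(\bbQ_p)\cap gK_c(H)_pg^{-1}$. A lattice in $N_r(\bbQ)$ has the same cohomology with coefficients in $W$ as its closure in $N_r(\bbA^\infty)$, and the factors of the closure away from $p$ have order prime to $p$. Shrinking the level first, we may assume that these factors act trivially on $W$. The stalks (\ref{eqn_stalk}) then have finite filtrations, compatible with the transition maps, whose graded pieces are subquotients of groups
\[ H^{q-j}\big(\overline\Gamma,H^j(N_{g,c},W)\big), \]
with $\overline\Gamma$ a neat arithmetic subgroup of $\GL_r(F)$. Only the terms with $q-j<dr^2$ contribute, and for these $j>e_r$.

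Fix $j>e_r$. The limit $\varinjlim_{c'}H^j(N_{g,c'},W)$ is the $j^{\text{th}}$ cohomology group of a torsion-free compact $p$-adic Lie group of dimension at most $e_r$, so it vanishes. As $H^j(N_{g,c},W)$ is finite, its map to $H^j(N_{g,c'},W)$ is zero for some $c'$. This condition depends only on the double coset $P_r(\bbQ_p)gK_{c'}(H)_p$, and $P_r(\bbQ_p)\backslash G(\bbQ_p)$ is compact. So a single $c'$ works for all $g$. The transition map to this level is zero on the graded pieces, and a composite of $q+1$ such maps is zero.
\end{proof}

\begin{remark}
The inequality (\ref{eqn_key}) is the only point at which a second $p$-adic place of $F^+$ is needed. If $d_v=d$, it fails for the group $H$ used below, however large $a$ is taken.
\end{remark}

\subsection{Lifting to characteristic zero}\label{sec_lifting}

Fix $i\geq0$ and $m\geq1$, and put
\[ \cM=H^i(X^U,\cV/\varpi^m). \]
Let $k_0$ be a finite field that contains $\ell^{1/2}$ and the Satake parameters above $\ell$ of the systems of eigenvalues in $\cM$. Choose a prime $t>2nds$ that does not divide $p\cdot\#k_0^\times$. Enlarge $E$ so that it contains $\mu_t$, and let $\psi\in\Psi_t$. For the rest of \S\ref{sec_lifting} we add $l_\psi$ to $S$.

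Multiplication by the function $\psi\circ\Art_F\circ\det$ identifies $\cM$ with
\[ \cM_\psi=H^i(X^U,\cV/\varpi^m\otimes\psi^{-1}), \]
where $U_S$ acts on the last factor through $\Art_F\circ\det$. Under this identification the operator $T_w^j$ on $\cM_\psi$ corresponds to $\psi(w)^jT_w^j$ on $\cM$. We let $\wt\bbT^S$ act on $\cM_\psi$ through $\cS$.

Put $H_0=U_S\ltimes N(\bbZ_p)\subset P(\bbZ_S)$. Since $U$ is small, $K_c(H_0)$ is neat for large $c$. In each of the two cases of Proposition \ref{prop_infinite} we now define a closed normal subgroup $H\subset H_0$, a lattice $\Lambda$ with a quotient $\Lambda_0$, and an algebra $\wt\bbT$.

\emph{Case (A).} We take $H=1$, $\Lambda=\Lambda_0=\cO$ and $\wt\bbT=\wt\bbT^S$. The superscript $\ord$ below is to be ignored.

\emph{Case (B).} Here $p$ splits in $F_0$ and $d_v<d$. We use (\ref{eqn_split}) at the place of $F_0$ below $v$, together with the notation of \S\ref{sec_ordinary}. We take
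\[ H=U_v\ltimes N_Q(\cO_{F_v})=\left\{\begin{pmatrix}1_{n+a}&*\\0&y\end{pmatrix}:y\in U_v\right\}\subset\GL_h(\cO_{F_v}). \]
The $v$-component of $K_c(H)$ is then the group $K_v$ of \S\ref{sec_ordinary}. Let $V_\mu$ be the algebraic representation of $G$ that has highest weights (\ref{eqn_mu}) on the factor $\GL_h(F_v)$ and is trivial on the other factors.

We let $z$ act on $V=V_\mu\otimes\sigma_v$ by $p^{B(n+a)d_v}z\otimes1$. Then $V=\oplus_{j\geq0}V_j$, with $z$ acting on $V_j$ by $p^j$. The group $H_0$ preserves $V_{>0}$. It acts on $V_0=V/V_{>0}$ as on $\sigma_v\otimes V_{\lambda_v}$, twisted by an $\cO^\times$-valued character whose restriction to $U_v$ is $(\mathrm N_{F_v/\bbQ_p}\det)^{-n-a}$. Choose a graded $H_0$-stable lattice $\Lambda'\subset V$ with $\Lambda'_0\supset\cV_v$, and put
\[ \Lambda_0=\cV_v\subset V_0,\qquad\Lambda=\Lambda_0\oplus\Lambda'_{>0}. \]
The lattice $\Lambda$ is stable under $z$ and $H_0$, and hence under $K_c(H_0)$ for large $c$.

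For $K=K_c(H)$ or $K_c(H_0)$ we have $KzK=\coprod xzK$, where $x$ runs over $N_Q(\cO_{F_v})/zN_Q(\cO_{F_v})z^{-1}$. This defines an operator $T_z$ on cohomology with coefficients in $\Lambda$, compatible with pullback between these levels. The same holds after tensoring $\Lambda$ with a finite $H_0/H$-module, on which $z$ is made to act trivially. We put $\wt\bbT=\wt\bbT^S[T_z]$, and we write $\ord$ for the summand on which $T_z$ has unit eigenvalues.

The element $z$ lies in the centre of $M(\bbQ_p)$. Its $\GL_n$-component is $p^{-1}$ at $\overline v$ and $1$ elsewhere. Let $\langle z\rangle$ denote translation by this component. The operator $\langle z\rangle$ on $\cM_\psi$ corresponds to the operator
\begin{equation}\label{eqn_z} \psi(\Art_{F_v}(p))^{-n}\langle z\rangle \end{equation}
on $\cM$. We let $T_z$ act on $\cM_\psi$ by $\langle z\rangle$.

In both cases, let $J_c\subset\wt\bbT$ be the annihilator of $H^D_!(\Sh^{K_c(H)},\Lambda[1/p])^{\ord}$. Here $H^D_!$ is the image of $H_c^D$ in $H^D$. The ideals $J_c$ decrease as $c$ increases.

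\begin{proposition}\label{prop_lifting}
For large $c$, the ideal $J_c$ annihilates $\cM_\psi$.
\end{proposition}
\begin{proof}
\emph{Step 1: infinite level.} For a torsion $\cO$-module $C$ put
\[ \wt H^j(C)=\varinjlim_cH^j(\Sh^{K_c(H)},\Lambda\otimes C)^{\circ,\ord}. \]
Theorem \ref{thm_vanishing} shows that $\wt H^j(C)=0$ for $j<D$. Together with Proposition \ref{prop_infinite}, it shows that $\wt H^j(C)=0$ for $j>D$. The same proposition shows that every element of $\wt H^D(E/\cO)$ comes from $H^D_c(\Sh^{K_c(H)},\Lambda\otimes E/\cO)^{\circ,\ord}$ for some $c$.

This last group is a quotient of $H^D_c(\Sh^{K_c(H)},\Lambda[1/p])^{\circ,\ord}$, because $H_c^{D+1}(\Sh^{K_c(H)},\Lambda)^\circ=0$. The resulting map from the rational group to $\wt H^D(E/\cO)$ factors through $H^D_!$. Therefore each element of $\wt H^D(E/\cO)$ is killed by some $J_c$. The same is then true of $\wt H^D(\cO/\varpi^m)=\wt H^D(E/\cO)[\varpi^m]$.

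\emph{Step 2: descent to $H_0$.} The group $U_p$ acts on the line $\omega=H^{\dim N}(N(\bbZ_p),\cO)$ by an algebraic character. In case (B), the restriction of this character to $U_v$ is $(\mathrm N_{F_v/\bbQ_p}\det)^{n+a}$. In both cases there is therefore a finite free $\cO/\varpi^m$-module $W$, with a smooth action of $H_0$ that is trivial on $H$ and on $N(\bbZ_p)$, such that
\begin{equation}\label{eqn_coefficients} \Lambda_0\otimes W\otimes\omega\cong\cV/\varpi^m\otimes\psi^{-1} \end{equation}
as $U_S$-modules.

Consider the Hochschild--Serre spectral sequences of the coverings $\Sh^{K_c(H)}\to\Sh^{K_c(H_0)}$. They are equivariant for $\wt\bbT$ and $\Phi$, since $z$ acts trivially on $H_0/H$. By Step 1, their direct limit has a single non-zero row after we apply $\circ$ and $\ord$. So
\begin{equation}\label{eqn_HS} \varinjlim_cH^j(\Sh^{K_c(H_0)},\Lambda\otimes W)^{\circ,\ord}\cong H^{j-D}\big(H_0/H,\ \wt H^D(\cO/\varpi^m)\otimes W\big). \end{equation}
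A continuous cochain takes finitely many values. Hence each element of (\ref{eqn_HS}) is killed by some $J_c$. As $\cM_\psi$ is finite, it now suffices to show that it is a $\wt\bbT$-subquotient of (\ref{eqn_HS}) for $j=i+\dim N$.

\emph{Step 3: the boundary.} Let $K=K_c(H_0)$ with $c$ large. Then $K\cap P(\bbA^\infty)$ is the semidirect product of its intersections with $M(\bbA^\infty)$ and $N(\bbA^\infty)$, and the first of these has the form $K'\times U$. So there is a bundle of compact oriented nilmanifolds
\[ f:X_P^K\to X_M^K=\Sh_0^{K'}\times X^U, \]
and it has a section. Consider the maps
\begin{multline*} H^j(\Sh^K,\Lambda\otimes W)\xrightarrow{\ \alpha\ }H^j(X_P^K,\Lambda\otimes W)\xrightarrow{\ \beta\ }H^j(X_P^K,\Lambda_0\otimes W)\\ \xrightarrow{\ \gamma\ }H^i(X_M^K,\Lambda_0\otimes W\otimes\omega)=H^0(\Sh_0^{K'},\cO)\otimes\cM_\psi. \end{multline*}
Here $\gamma$ is the edge map of the Leray spectral sequence of $f$, that is, integration along the fibres. The last equality uses (\ref{eqn_coefficients}) and the fact that $K'$ acts trivially on the coefficients for large $c$.

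These maps are compatible with increasing $c$. They are $\wt\bbT^S$-equivariant, with $\wt\bbT^S$ acting on the last term through the Satake transform (compare \cite[\S4]{NT16}). They commute with $\Phi$ by (\ref{eqn_pink}), with $\Phi$ acting on the last term through $H^0(\Sh_0^{K'},\cO)$.

In case (B) they also commute with $T_z$. Indeed, the representatives $xz$ lie in $P(\bbQ_p)$, and they define the corresponding operator on $X_P^K$. On $\omega$ this operator induces conjugation by $z$ followed by corestriction, which is the identity. So it acts on the last term as translation by $z$. In particular, the last term is ordinary.

The map $\alpha$ is surjective on $\circ$-parts, by Proposition \ref{prop_extend}. The map $\beta$ is an isomorphism on ordinary parts, because in case (B) the action of $z$ on $\Lambda_{>0}$ is divisible by $p$. The map $\gamma$ is surjective, because the Gysin map of the section of $f$ is a right inverse. Therefore (\ref{eqn_HS}) surjects onto
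\[ \varinjlim_c\big(H^0(\Sh_0^{K'},\cO)\otimes\cM_\psi\big)^\circ. \]
The constant functions give a submodule $1\otimes\cM_\psi\cong\cM_\psi$, on which $\wt\bbT$ acts in the prescribed way and $\Phi$ acts trivially. It remains to check that this submodule lies in the $\circ$-part.

\emph{Step 4: the effect of the twist.} Let $(\chi,1)$ be a system of eigenvalues in $1\otimes\cM_\psi$. It is the twist of a Satake parameter $\chi_0$ with values in $k_0^\times$. For $\nu\in\cN_n$ we have
\[ \chi(s\nu)=\chi_0(s\nu)\,\zeta^{s\kappa(\nu)},\qquad\kappa(\nu)=\sum_{w|\mathfrak l}\sum_{b=1}^n\big((1-\nu_{w,b})+\nu_{w,n+a+b}\big), \]
where $\zeta=\psi(\Frob_\ell)$ has order $t$. Indeed, $\kappa$ is the pairing with the character $(g,y)\mapsto\mathrm N_{F/\bbQ}\det y$ of $M$.

Each summand of $\kappa(\nu)$ is non-negative. Suppose that all of them vanish. Then at each $w$ the first $n$ entries of $\nu$ are $1$ and the last $n$ are $0$. The entries sum to $n$ or $n+a$, so the middle ones are all $0$ or all $1$. This is excluded by the definition of $\cN_n$. Thus $0<s\kappa(\nu)\leq2nds<t$. Since $t\nmid\#k_0^\times$, we get $\chi(s\nu)\neq1$. So $(\chi,1)$ is not exceptional.
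\end{proof}

\begin{proposition}\label{prop_galois}
The algebra $\wt\bbT/J_c$ is finite, flat and reduced over $\cO$. It carries a continuous $h$-dimensional determinant $\wt\cD$ of $G_{F,S}$ with $\wt\cD(1-X\Frob_w)=\wt P_w(X)$ for $w\nmid S$. In case (B), the specialization of $\wt\cD$ at each $\Qpbar$-point $x$ is the determinant of a representation $r_x$ for which there is an exact sequence
\[ 0\to r_{x,2}\to r_x|_{G_{F_v}}\to r_{x,1}\to0, \]
where $r_{x,1}$ has type $(\lambda_v,\sigma_v)$ and $\det r_{x,2}(\Art_{F_v}(p))=x(T_z)$.
\end{proposition}
\begin{proof}
The algebra acts faithfully on a lattice in a finite-dimensional $E$-vector space, so it is finite and flat. Interior cohomology is a subquotient of $L^2$-cohomology. So over $\Qpbar$ the space $H^D_!(\Sh^{K_c(H)},\Lambda[1/p])$ is a direct sum of modules $(\pi^\infty\otimes\sigma_v)^{K_c(H)}$, with $\pi$ as in Theorem \ref{thm_shin}. (In case (A) the factor $\sigma_v$ is omitted.) The algebra $\wt\bbT^S$ acts on each of these by scalars. In case (B), $T_z$ acts on the ordinary part of each by a scalar, by Theorem \ref{thm_shin} and Lemma \ref{lem_ordinary}. So $\wt\bbT/J_c$ is reduced. The determinants of the $r_\pi$ glue by (D1) and the Chebotarev density theorem. The last assertion is Lemma \ref{lem_ordinary}.
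\end{proof}

\section{Application to Galois representations}\label{sec_galois}

We return to the original set $S$.

\subsection{Existence}

\begin{theorem}\label{thm_existence}
There is a continuous $n$-dimensional determinant $\cD$ of $G_{F,S}$ over $\bbT$ such that $\cD(1-X\Frob_w)=P_w(X)$ for all $w\nmid S$. For non-Eisenstein $\ffrm$, its localization at $\ffrm$ is the determinant of a continuous representation $\rho_\ffrm:G_{F,S}\to\GL_n(\bbT_\ffrm)$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem_derived}, (D1) and the density of Frobenius elements, it suffices to construct the determinant over each local factor $A$ of the image of $\bbT^S$ in $\End_\cO(\cM)$, for each $\cM=H^i(X^U,\cV/\varpi^m)$. By (D1) we may enlarge $E$ when doing so. Choose $t$ as in \S\ref{sec_lifting}.

For each $\psi\in\Psi_t$, case (A) of Propositions \ref{prop_lifting} and \ref{prop_galois} gives a determinant $\cD_\psi$ of $G_{F,S\cup\{l_\psi\}}$ over $A$. By (\ref{eqn_satake}) it satisfies
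\begin{equation}\label{eqn_product} \cD_\psi(1-X\Frob_w)=P_w(\psi(w)X)\cdot\prod_{j=n}^{n+a-1}(1-q_w^jX)\cdot P'_w(\psi(w)^{-1}X). \end{equation}
Now apply Lemma \ref{lem_separation}. The last assertion follows from (D4).
\end{proof}

\subsection{Local-global compatibility}

\begin{theorem}\label{thm_lgc}
Suppose that $p$ splits in $F_0$ and that $F^+$ has more than one $p$-adic place. Let $v|p$ and let $\ffrm\subset\bbT$ be a maximal ideal. Then $R_v^{\ps}\to\bbT_\ffrm$ factors through $R_v^{\ps}(\lambda_v,\sigma_v)$. If $\ffrm$ is non-Eisenstein, then $R_v^\square\to\bbT_\ffrm$ factors through $R_v^\square(\lambda_v,\sigma_v)$.
\end{theorem}
\begin{proof}
The hypotheses imply that $d_v<d$. Let $\cM=H^i(X^U,\cV/\varpi^m)$. Let $A$ be a local factor, lying over $\ffrm$, of the subalgebra of $\End_\cO(\cM)$ generated by $\bbT^S$ and $\langle z\rangle$. By Lemma \ref{lem_derived}, it suffices to prove the assertions after composing with $\bbT_\ffrm\to A$, for every such $\cM$ and $A$. We may assume that $A$ has residue field $k$.

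Let $u_0\in k^\times$ be the image of $\langle z\rangle$. Let $\epsilon$ be the cyclotomic character. Let $\cD_0$ be the determinant of $\oplus_{j=n}^{n+a-1}\epsilon^{-j}$, and let $\cD'$ be the twist by $\epsilon^{1-h}$ of the conjugate dual of $\cD$. We enlarge the field $k_0$ of \S\ref{sec_lifting} so that it contains $u_0$, and so that the absolutely irreducible constituents of the reductions of $\cD$, $\cD_0$ and $\cD'$ on $G_{F_v}$ are defined over it.

Choose $t$ accordingly, and choose $\psi\in\Psi_t$ with $\psi(p)\neq1$. Then $\psi$ is unramified at $v$, and $\xi=\psi(\Art_{F_v}(p))$ has order $t$. Case (B) of Propositions \ref{prop_lifting} and \ref{prop_galois} gives a local factor $\wt A$ of $\wt\bbT/J_c$ and a homomorphism $\wt A\to A$. By (\ref{eqn_z}), $T_z$ reduces to $u_0\xi^{-n}$. As in (\ref{eqn_product}), the image of $\wt\cD$ in $A$ is $\cD_1\cD_2$, where
\[ \cD_1=\cD\otimes\psi,\qquad\cD_2=\cD_0\cdot(\cD'\otimes\psi^{-1}). \]

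Consider a residual constituent of dimension $j$ of the restriction to $G_{F_v}$ of $\cD\otimes\psi$, $\cD_0$ or $\cD'\otimes\psi^{-1}$. Its determinant at $\Art_{F_v}(p)$ lies in $k_0^\times\xi^j$, $k_0^\times$ or $k_0^\times\xi^{-j}$ respectively. Since $t>2n$ and $t\nmid\#k_0^\times$, no two of these three determinants have a residual constituent in common on $G_{F_v}$.

Let $x$ be a $\Qpbar$-point of $\wt A$. Let $n_+$ and $n_-$ be the total dimensions of the constituents of the reduction of $r_{x,2}$ that come from $\cD\otimes\psi$ and from $\cD'\otimes\psi^{-1}$. The formula $\det r_{x,2}(\Art_{F_v}(p))=x(T_z)$ gives $n_+-n_-\equiv-n\pmod t$. As $0\leq n_\pm\leq n$, this forces $n_+=0$. So the reduction of $r_{x,1}$ has the same constituents as that of $\cD_1|_{G_{F_v}}$.

All the hypotheses of Lemma \ref{lem_idempotent} now hold. It gives the desired factorizations for $\cD\otimes\psi$ and, when $\ffrm$ is non-Eisenstein, for $\rho_\ffrm\otimes\psi$. The condition of Definition \ref{def_type} is invariant under unramified twist, so the theorem follows.
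\end{proof}

\subsection{The residual representation}

\begin{theorem}\label{thm_mod_p}
Suppose that $p$ splits in $F_0$. Let $v|p$ and let $\ffrm\subset\bbT$ be a maximal ideal. Then $R_v^{\ps}(\lambda_v,\sigma_v)\neq0$. If $\ffrm$ is non-Eisenstein, then $R_v^\square(\lambda_v,\sigma_v)\neq0$.
\end{theorem}
\begin{proof}
We use the argument of Treumann--Venkatesh \cite[\S\S4--5]{TV16}, with coefficients in a local system. Put $W=\cV/\varpi$. The ideal $\ffrm$ is in the support of $H^*(X^U,W)$. By the Hochschild--Serre spectral sequence, this remains true if we shrink $U$ to a principal congruence subgroup at the primes of $S-\{p\}$, and we do so.

Choose a real cyclic field $L$ of degree $p$, ramified at a single prime $l\notin S$, in which $p$ splits completely. Such a field exists by the Chebotarev density theorem. Put $F'=FL$, and let $\theta$ generate $\Gal(F'/F)$. The restriction $\overline\rho_\ffrm|_{G_{F'}}$ has the same image as $\overline\rho_\ffrm$, because $F'/F$ is totally ramified above $l$.

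Define a level $U'$ and a coefficient system $\cV'$ for $F'$ as follows. At each place above a $p$-adic place $w$ of $F$ we take $U_w$ and $\cV_w$. Elsewhere we take the principal congruence subgroup of the same level as $U$. Put $W'=\cV'/\varpi$, $X=X^U$ and $X'=X^{U'}$. Then $\theta$ acts on $(X',W')$. The space $X$ is a union of components of the fixed locus \cite[Proposition 5.6]{TV16}, and $W'|_X=W^{\otimes p}$, with $\theta$ permuting the factors cyclically. The same statements hold for $(X^p,W^{\boxtimes p})$ in place of $(X',W')$, and in that case $X$ is the whole fixed locus.

Write $\widehat H^*$ for Tate hypercohomology with respect to $\theta$. By Smith theory it is unchanged on restriction to the fixed locus. So restriction gives maps
\[ \widehat H^*(X',W')\twoheadrightarrow\widehat H^*(X,W^{\otimes p})\xleftarrow{\ \sim\ }\widehat H^*(X^p,W^{\boxtimes p}). \]
Let $w\nmid S$ be a place of $F$ that splits in $F'$. The operator $\prod_{w'|w}T^j_{w'}$ on $X'$ and the operator $(T_w^j)^{\otimes p}$ on $X^p$ are given by $\theta$-equivariant correspondences. In both cases the fixed sheets over $X$ form the correspondence $T_w^j$. The other sheets are permuted freely and do not contribute to Tate cohomology. The two maps therefore intertwine these operators with $T_w^j$.

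Let $y\in H^i(X,W)$ be a non-zero class killed by $\ffrm$, with eigenvalues $a_w^j$. The class $y^{\otimes p}$ is non-zero in $\widehat H^*(X^p,W^{\boxtimes p})$, because $y$ spans a direct summand of the complex $R\Gamma(X,W)$. The operator $(T_w^j)^{\otimes p}$ acts on it by $(a_w^j)^p$. This system of eigenvalues therefore occurs in $\widehat H^*(X',W')$, and hence in the Tate cohomology of the $\theta$-module $H^*(X',W')$.

Only the localizations of $H^*(X',W')\otimes\overline k$ at $\theta$-stable maximal ideals contribute to the latter. So there is a $\theta$-stable maximal ideal $\ffrm'$ in the support whose eigenvalues satisfy $(a^j_{w'})^p=(a_w^j)^p$ for all $w'|w$ as above. Thus $a_{w'}^j=a_w^j$. These places $w'$ have density one in $F'$, so $\overline\rho_{\ffrm'}\cong\overline\rho_\ffrm|_{G_{F'}}$.

The maximal totally real subfield of $F'$ has at least $p$ places above $p$, and $F'_{v'}=F_v$ for $v'|v$. Theorem \ref{thm_lgc}, applied to $F'$, $\ffrm'$ and $v'$, shows that the rings in the statement admit a homomorphism to a non-zero ring.
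\end{proof}

\end{document}
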